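# The conformal area of surfaces of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1982 P. Li and S.-T. Yau defined the conformal area of a closed surface with a conformal structure. In genus $\gamma$ their argument bounds it by $(2\pi+o(1))\gamma$, and to our knowledge this constant has not been lowered since. We determine the optimal constant. The largest conformal area of a closed surface $M$, orientable or not, is asymptotic to $\frac{\pi}{4}|\chi(M)|$, which is $\frac{\pi}{2}\gamma$ in the orientable case. This rate can be approached using target spheres whose dimension does not depend on the genus, but no fixed dimension achieves it. The upper bound extends to closed hyperbolic manifolds of any dimension.

## 1. Introduction

### 1.1. Preliminaries

Let $M$ be a closed connected manifold of dimension $d\geqslant2$ and let $c$ be a conformal class on $M$. Consider conformal immersions $F\colon(M,c)\to\mathbb S^n$, with branch points allowed if $d=2$. Following Li and Yau [LY], set
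$$
V_n(M,c)=\inf_F\ \sup_{T}\ \operatorname{Vol}\big(M,(T\circ F)^*g_{can}\big),
$$
where $T$ runs over the Möbius group of $\mathbb S^n$. These numbers do not increase with $n$. Their limit
$$
V(M,c)=\lim_{n\to\infty}V_n(M,c)
$$
is the *conformal volume*, or the *conformal area* if $d=2$. It bounds the Willmore energy from below and the first positive Laplace eigenvalue $\lambda_1$ from above.

**Theorem 1.1** ([LY, EI]).

1. For every metric $g\in c$ one has $\lambda_1(g)\operatorname{Vol}(M,g)^{2/d}\leqslant d\,V(M,c)^{2/d}$.
2. For every conformal class $c$ on the orientable surface $\Sigma_\gamma$ of genus $\gamma$ one has
$$
V(\Sigma_\gamma,c)\leqslant V_2(\Sigma_\gamma,c)\leqslant4\pi\left\lfloor\frac{\gamma+3}{2}\right\rfloor.\tag{1.1}
$$

Here (1.1) comes from a meromorphic function of the smallest degree guaranteed by Brill–Noether theory. Conformal classes of large conformal area are supplied by hyperbolic surfaces with a large spectral gap.

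**Theorem 1.2** ([AM]). For every $\varepsilon>0$, the Weil–Petersson probability that a hyperbolic metric $h$ on $\Sigma_\gamma$ satisfies $\lambda_1(h)\geqslant\frac14-\varepsilon$ tends to $1$ as $\gamma\to\infty$.

The first sequence of closed hyperbolic surfaces with $\gamma\to\infty$ and $\lambda_1\to\frac14$ was constructed by Hide and Magee [HM].

### 1.2. Main results

We study the topological invariants
$$
V_n(M)=\sup_cV_n(M,c),\qquad V(M)=\sup_cV(M,c)
$$
of a closed surface $M$.

The conformal area has been computed in few cases. It equals $4\pi$ for $\mathbb S^2$ and $6\pi$ for $\mathbb{RP}^2$ [LY]. Montiel and Ros [MR] and Bryant [Br2] found it on a part of the moduli space of tori; see [NW] for a recent account. Jammes [Ja] proved that its infimum over conformal classes is bounded independently of the topology. For the supremum, Theorems 1.1 and 1.2 give
$$
\left(\frac\pi2-o(1)\right)\gamma\leqslant V(\Sigma_\gamma)\leqslant(2\pi+o(1))\gamma .
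$$
The upper bound is sharp for $V_2$. The eigenvalue bound that follows from (1.1) was improved by Karpukhin and Vinokurov [KV] and by Ros [Ro]. Their test maps are not conformal, so those results give no upper bound for $V$.

The following theorem closes this gap.

**Theorem 1.3.** Let $M$ range over all closed surfaces, orientable or not.

(i) One has
$$
\lim_{\chi(M)\to-\infty}\frac{V(M)}{|\chi(M)|}=\frac\pi4 .
$$
In particular, $V(\Sigma_\gamma)\sim\frac\pi2\gamma$.

(ii) There are constants $C$ and $n_0$ such that for all $n\geqslant n_0$
$$
\limsup_{\chi(M)\to-\infty}\frac{V_n(M)}{|\chi(M)|}\leqslant\frac\pi4+\frac{C}{\log^2n}.
$$

(iii) For every $n\geqslant2$
$$
\liminf_{\gamma\to\infty}\frac{V_n(\Sigma_\gamma)}{|\chi(\Sigma_\gamma)|}>\frac\pi4 .
$$

**Corollary 1.4.** Fix $n\geqslant2$ and $\varepsilon>0$. With Weil–Petersson probability tending to $1$ as $\gamma\to\infty$, a conformal class $c$ on $\Sigma_\gamma$ satisfies
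$$
\left|\frac{V(\Sigma_\gamma,c)}{\gamma}-\frac\pi2\right|<\varepsilon\qquad\text{and}\qquad V(\Sigma_\gamma,c)<V_n(\Sigma_\gamma,c).
$$

Thus no single sphere computes the conformal area of all surfaces.

The upper bound has to hold in every conformal class, including classes close to the boundary of the moduli space. It also has to hold for every Möbius transformation, including those that magnify arbitrarily small balls. We build the immersion from three pieces.

- The first piece carries almost all of the area and controls the Möbius transformations of moderate size. It is a finite-dimensional reduction of the embedding of hyperbolic space into $L^2$ used by Besson, Courtois and Gallot [BCG].
- The second piece controls the strongly magnifying transformations, uniformly as closed geodesics collapse.
- The third piece makes the map exactly conformal.

The third piece comes from the Nash embedding theorem, through the next statement.

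**Proposition 1.5.** Let $(M,g)$ be a closed Riemannian $d$-manifold and put $\nu_d=d(3d+11)/2$. Let $f\colon M\to\mathbb R^m$ be a smooth map that is *short*, i.e. $f^*g_{eucl}\leqslant g$. Then
$$
V_{m+\nu_d}(M,[g])\leqslant\sup_{p\in\mathbb R^m,\ t>0}\int_M\left(\frac{2t}{t^2+|f-p|^2}\right)^ddv_g .
$$

### 1.3. Discussion

Theorem 1.3 does not determine the growth rate of $V_n$ for any fixed $n\geqslant3$. The proof of (iii) is by compactness and gives no explicit gap. We do not know whether the logarithmic rate in (ii) is optimal.

The constant $\frac\pi4|\chi(M)|$ is one eighth of the hyperbolic area, which is the spherical volume of [BCG]. The same quantity governs the random harmonic maps studied by Song [So]. Theorem 2.4 below gives the corresponding upper bound in every dimension:
$$
V(M,[h])\leqslant(1+o(1))\left(\frac{(d-1)^2}{4d}\right)^{d/2}\operatorname{Vol}(M,h)
$$
for closed hyperbolic $d$-manifolds of volume tending to infinity. By Theorem 1.1, this is asymptotically sharp along any such sequence with $\lambda_1\to(d-1)^2/4$. For $d\geqslant3$ we do not claim that such a sequence exists.

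The proof of (i) also shows that the supremum of $\lambda_1\cdot\operatorname{Area}$ over all metrics on a surface $M$ is asymptotic to $2V(M)$.

### Notation

The letter $h$ always denotes a metric of constant curvature $-1$. We write $\operatorname{dist}$ for its distance, $B(x,r)$ for its open balls and $|E|$ for the volume of a set $E$. For a surface, $|M|=2\pi|\chi(M)|$. We put
$$
b_d=\frac{(d-1)^2}{4d},\qquad K_t(r)=\left(\frac{2t}{t^2+r^2}\right)^d .
$$
The letter $C$ denotes positive constants that depend only on $d$ and may change from line to line.

### Plan of the paper

Section 2 collects the facts from hyperbolic geometry that we need and states the main estimate, Theorem 2.4. In Section 3 we derive Theorem 1.3 and Corollary 1.4 from it. In Section 4 we prove Proposition 1.5 and construct the first two pieces of the immersion. Section 5 contains the proof of Theorem 2.4.

## 2. Geometry of hyperbolic manifolds

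Throughout this section $(M,h)=\mathbb H^d/\Gamma$ is closed. No lower bound on the injectivity radius is assumed. We fix $\delta=\delta(d)\in(0,\frac1{10}]$ so that $4\delta$ is smaller than the Margulis constant of $\operatorname{Isom}(\mathbb H^d)$.

### 2.1. Nets and cells

Let $\{x_i\}$ be a maximal $\delta$-separated subset of $M$. Let $\{M_i\}$ be its Voronoi cells, with ties broken so that they form a measurable partition of $M$. Then
$$
B(x_i,\delta/2)\subset M_i\subset B(x_i,\delta),\qquad 0<|M_i|\leqslant C .
$$

**Lemma 2.1.** A ball of radius $r$ contains at most $Ce^{2(d-1)r}$ of the points $x_i$.

*Proof.* Let $v(r)$ be the volume of a ball of radius $r$ in $\mathbb H^d$. If $x_i\in B(x,r)$, then
$$
B(x_i,\delta/2)\subset B(x,r+\delta)\subset B(x_i,2r+\delta).
$$
By the Bishop–Gromov inequality, the first ball occupies at least the fraction $v(\delta/2)/v(2r+\delta)$ of the third, and hence of the second. The balls $B(x_i,\delta/2)$ are disjoint, so there are at most $v(2r+\delta)/v(\delta/2)$ of them. ∎

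### 2.2. Charts in the thick and thin parts

**Lemma 2.2.** There is $m_0=m_0(d)$ with the following property. For every $x\in M$ there is a smooth map $u\colon B(x,2\delta)\to\mathbb R^{m_0}$ such that $|u|\leqslant C$, $|du|\leqslant C$ and
$$
\big|\{|u-p|\leqslant r\}\big|\leqslant Cr^d\qquad\text{for all }p\in\mathbb R^{m_0},\ r>0 .\tag{2.1}
$$

*Proof.* **Case $d=2$.** Let $\tilde x$ be a lift of $x$, and let $\Gamma_x$ be generated by the elements of $\Gamma$ that move $\tilde x$ by at most $4\delta$. The ball $B(x,2\delta)$ is isometric to the image of $B(\tilde x,2\delta)$ in $\mathbb H^2/\Gamma_x$. If $\Gamma_x$ is trivial, take normal coordinates for $u$.

Otherwise, by the Margulis lemma, $\Gamma_x$ is infinite cyclic, since $\Gamma$ is cocompact and torsion-free. In Fermi coordinates about its axis one has $h=d\rho^2+\cosh^2\!\rho\,ds^2$, and a generator acts by
$$
(s,\rho)\mapsto(s+\ell,\pm\rho),\qquad\ell>0.
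$$
The sign is $+$ for a two-sided geodesic and $-$ for a one-sided geodesic.

Let $\rho_0=\rho(\tilde x)$. Some nontrivial element of $\Gamma_x$ moves $\tilde x$ by at most $4\delta$. Its square is a translation of length at least $2\ell$ that moves $\tilde x$ by at most $8\delta$. The displacement formula for translations gives $\sinh\ell\,\cosh\rho_0\leqslant\sinh4\delta$. Hence on $B(x,2\delta)$
$$
\ell\cosh\rho\leqslant e^{2\delta}\sinh4\delta\leqslant1 .\tag{2.2}
$$

Put $\omega=1$ in the two-sided case and $\omega=e^{\pi is/\ell}$ in the one-sided case. Define $u=(u_1,u_2,u_3)$, with values in $\mathbb R\times\mathbb C\times\mathbb C$, by
$$
u_1=\sqrt{\rho^2+\ell^2}-\sqrt{\rho_0^2+\ell^2},\qquad u_2=\frac{\ell\rho\,\omega}{\sqrt{\rho^2+\ell^2}},\qquad u_3=\ell\cosh\rho\;e^{2\pi is/\ell}.
$$
These functions are smooth and $\Gamma_x$-invariant. By (2.2), on the ball each of them satisfies $|u_j|\leqslant1$, $|\partial_\rho u_j|\leqslant1$ and $|\partial_su_j|\leqslant2\pi\cosh\rho$. This gives the bounds on $u$ and $du$.

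The sum $u_1+|u_2|$ is a function of $|\rho|$ alone. Its derivative is $a+b^3$, where
$$
a=\frac{|\rho|}{\sqrt{\rho^2+\ell^2}},\qquad b=\frac{\ell}{\sqrt{\rho^2+\ell^2}} .
$$
Since $a^2+b^2=1$, we have $a+b^3\geqslant a^3+b^3\geqslant1/\sqrt2$. On the set $\{|u-p|\leqslant r\}$ the sum $u_1+|u_2|$ varies by at most $4r$. Therefore $\rho$ is confined there to a set of measure at most $12r$.

For fixed $\rho$, as $s$ runs over $[0,\ell)$, the point $u_3$ goes once around a circle, with speed $2\pi$ relative to the length element $\cosh\rho\,ds$. The part of a circle inside a disc of radius $r$ has length at most $2\pi r$. So each slice $\rho=\mathrm{const}$ of our set has hyperbolic length at most $r$. Integrating over the fundamental domain $0\leqslant s<\ell$ gives (2.1) with $C=12$.

**Case $d\geqslant3$.** This case is not needed for Theorem 1.3. We use a theorem of Eriksson-Bique [EB]: a subset of diameter at most $1$ in a complete $d$-manifold with $|\mathrm{sec}|\leqslant1$ has a bi-Lipschitz embedding into a Euclidean space, with distortion and dimension bounded in terms of $d$. It gives a map $u_0$ on $B(x,3\delta)$ with $u_0(x)=0$ and
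$$
\operatorname{dist}(y,z)\leqslant|u_0(y)-u_0(z)|\leqslant C\operatorname{dist}(y,z).
$$

Fix $0<\sigma<\min\{\delta,\operatorname{inj}(M)/10\}$. Mollifying $u_0$ gives a smooth map $u'$ on $B(x,2\delta)$ with $|du'|\leqslant C$ and $|u'-u_0|\leqslant\sigma/4$. Then $|u'(y)-u'(z)|\geqslant\frac12\operatorname{dist}(y,z)$ whenever $\operatorname{dist}(y,z)\geqslant\sigma$.

Next take a maximal $\sigma$-separated set $\{y_l\}$ in $M$. Split it into at most $C$ classes, each of which is $6\sigma$-separated. Multiply the normal coordinates at $y_l$ by a cutoff function that equals $1$ on $B(y_l,2\sigma)$, is supported in $B(y_l,3\sigma)$ and has gradient at most $2/\sigma$. Add these products within each class, and let $u''$ be the direct sum over the classes. Then $|u''|+|du''|\leqslant C$.

Two points at distance less than $\sigma$ lie in a common ball $B(y_l,2\sigma)$, so for them $|u''(y)-u''(z)|\geqslant\frac12\operatorname{dist}(y,z)$. Hence for $u=(u',u'')$ the set in (2.1) has diameter at most $4r$. It also lies in $B(x,2\delta)$, and (2.1) follows. ∎

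### 2.3. A radial kernel

**Lemma 2.3.** For every $R\geqslant2$ there is $k\in C_c^\infty((0,R))$ such that the function $k(x,y)=k(\operatorname{dist}(x,y))$ on $\mathbb H^d\times\mathbb H^d$ satisfies
$$
\int_{\mathbb H^d}k(x,y)^2\,dy=1,\qquad\int_{\mathbb H^d}|\partial_\xi k(x,y)|^2\,dy\leqslant b_d+\frac C{R^2}
$$
for every $x$ and every unit vector $\xi\in T_x\mathbb H^d$.

*Proof.* Fix a nonzero $w_0\in C_c^\infty((\frac12,1))$. Put $w(r)=w_0(r/R)$ and $k(r)=w(r)(\sinh r)^{-(d-1)/2}$. Then $\int k^2\sinh^{d-1}r\,dr=\int w^2dr$, and integration by parts gives
$$
\int(k')^2\sinh^{d-1}r\,dr=\int\left((w')^2+\Big(\frac{(d-1)^2}4+\frac{(d-1)(d-3)}{4\sinh^2r}\Big)w^2\right)dr .
$$
The right-hand side is at most $\big(\frac{(d-1)^2}{4}+\frac C{R^2}\big)\int w^2dr$.

We have $|\partial_\xi k(x,y)|=|k'(r)\cos\theta|$, where $\theta$ is the angle at $x$ between $\xi$ and the direction of $y$. The mean of $\cos^2\theta$ over the unit sphere is $1/d$. Normalizing $k$ completes the proof. ∎

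### 2.4. The main estimate

**Theorem 2.4.** For every $d\geqslant2$ there are constants $C$ and $N_0$ with the following property. Let $(M,h)$ be a closed hyperbolic $d$-manifold, orientable or not, and suppose that $N=\min\{n,|M|\}\geqslant N_0$. Then
$$
V_n(M,[h])\leqslant b_d^{\,d/2}\,|M|\left(1+\frac{C}{\log^2N}\right).
$$

The proof occupies Sections 4 and 5. For surfaces $b_2=\frac18$, and the leading term is $\frac\pi4|\chi(M)|$.

## 3. Proof of Theorem 1.3

### 3.1. Part (i)

If $\chi(M)<0$, every conformal class on $M$ contains a hyperbolic metric. Theorem 2.4 with $n\geqslant|M|$ gives, for large $|\chi(M)|$,
$$
V(M)\leqslant\frac\pi4|\chi(M)|\left(1+\frac C{\log^2|\chi(M)|}\right).\tag{3.1}
$$

By Theorem 1.2 there are hyperbolic metrics $h_\gamma$ on $\Sigma_\gamma$ with $\lambda_1(h_\gamma)\geqslant\frac14-o(1)$. Theorem 1.1 yields
$$
V(\Sigma_\gamma)\geqslant\tfrac12\lambda_1(h_\gamma)|\Sigma_\gamma|\geqslant\left(\frac\pi4-o(1)\right)|\chi(\Sigma_\gamma)| .\tag{3.2}
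$$

Now let $M$ be non-orientable. It is the connected sum of some $\Sigma_\gamma$ with one or two projective planes, so $\chi(M)$ and $\chi(\Sigma_\gamma)$ differ by at most $2$. We use the following result of Karpukhin and Medvedev [KM]. If $\Omega$ is a smooth domain in a closed surface $(M,g)$, then
$$
\sup_{g'\in[g]}\lambda_1(g')\operatorname{Area}(M,g')\geqslant\lambda_1^N(\Omega,g)\operatorname{Area}(\Omega,g),
$$
where $\lambda_1^N$ is the first positive Neumann eigenvalue.

Let $\Omega_\varepsilon$ be the complement of a disc of radius $\varepsilon$ in $(\Sigma_\gamma,h_\gamma)$. Regard it as a domain in $M$ and extend $h_\gamma$ from $\Omega_\varepsilon$ to a metric on $M$. The inequality above and Theorem 1.1 give
$$
2V(M)\geqslant\lambda_1^N(\Omega_\varepsilon,h_\gamma)\,|\Omega_\varepsilon| .
$$
As $\varepsilon\to0$ one has $\lambda_1^N(\Omega_\varepsilon,h_\gamma)\to\lambda_1(h_\gamma)$ by [An]. Hence the lower bound in (3.2) also holds for $V(M)$. Together with (3.1), this proves (i).

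### 3.2. Part (ii)

Fix $n\geqslant N_0$. Once $|M|\geqslant n$, Theorem 2.4 applies with $N=n$ to every conformal class on $M$. This proves (ii).

### 3.3. Part (iii)

We use a theorem of Bryant [Br1]: a finite-dimensional round sphere contains no minimal surface of constant negative curvature, not even locally. By Theorem 1.2, part (iii) follows from the next proposition.

**Proposition 3.1.** For every $n\geqslant2$ there is $\varepsilon_n>0$ such that every closed orientable hyperbolic surface with $\lambda_1(h)\geqslant\frac14-\varepsilon_n$ satisfies
$$
V_n(M,[h])\geqslant\left(\tfrac18+\varepsilon_n\right)|M| .
$$

*Proof.* Suppose not. Then for a sequence of numbers $\varepsilon\to0$, $\varepsilon<\frac14$, there are surfaces $(M,h)$ with $\lambda_1(h)\geqslant\frac14-\varepsilon$ and branched conformal immersions $F\colon M\to\mathbb S^n$ all of whose Möbius images have area at most $(\frac18+\varepsilon)|M|$.

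By Hersch's balancing lemma (see [LY]) we may assume that $\int_MF\,dv_h=0$. By conformality,
$$
\int_M|dF|^2dv_h\leqslant\left(\tfrac14+2\varepsilon\right)|M| .
$$
Expand $F=\sum_{j\geqslant1}c_j\varphi_j$, with $c_j\in\mathbb R^{n+1}$, in orthonormal eigenfunctions of the positive Laplacian $\Delta$. Then $\sum|c_j|^2=|M|$. The numbers $\mu_j=\lambda_j-\frac14+\varepsilon$ are non-negative, and
$$
\sum_{j\geqslant1}\mu_j|c_j|^2\leqslant3\varepsilon|M| .
$$

Write $F=G+H$, where $G$ collects the terms with $\lambda_j\leqslant1$. For these terms $\mu_j^2\leqslant\mu_j$. For the remaining terms $1+\lambda_j\leqslant3\mu_j$. Therefore
$$
\int_M\left(\big|(\Delta-\tfrac14+\varepsilon)G\big|^2+|H|^2+|dH|^2\right)dv_h\leqslant9\varepsilon|M| .\tag{3.3}
$$

Cut $M$ into pairs of pants, and each pair of pants into two ideal triangles. This gives $|M|/\pi$ disjoint open ideal triangles, each containing an embedded open disc of radius $\frac12\log3$. On one of these discs the integral of the integrand in (3.3) is at most $9\pi\varepsilon$. Identify that disc isometrically with a fixed disc $D\subset\mathbb H^2$, and let $D'$ be a smaller concentric disc.

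As $\varepsilon\to0$ we have $H\to0$ in $H^1(D)$. Since $|F|=1$, both $G$ and $\Delta G$ are bounded in $L^2(D)$. By interior elliptic estimates, $G$ is bounded in $H^2(D')$. Along a subsequence, $G$ and $F$ therefore converge strongly in $H^1(D')$ to a map $F_\infty$ with
$$
\Delta F_\infty=\tfrac14F_\infty,\qquad|F_\infty|=1 .
$$
The map $F_\infty$ is smooth, and it is weakly conformal because the convergence is strong.

Applying $\Delta$ to $|F_\infty|^2=1$ gives $|dF_\infty|^2=\frac14$. Thus $F_\infty$ is a conformal harmonic map into $\mathbb S^n$ with induced metric $h/8$. It is a minimal immersion of constant curvature $-8$, which contradicts Bryant's theorem. ∎

### 3.4. Proof of Corollary 1.4

Let $0<\eta\leqslant\varepsilon_n$. With probability tending to $1$, the hyperbolic metric in $c$ has $\lambda_1\geqslant\frac14-\eta$. For such $c$, Theorem 1.1, inequality (3.1) and Proposition 3.1 give
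$$
\left(\tfrac18-\tfrac\eta2\right)|\Sigma_\gamma|\leqslant V(\Sigma_\gamma,c)\leqslant\left(\tfrac18+o(1)\right)|\Sigma_\gamma|,\qquad V_n(\Sigma_\gamma,c)\geqslant\left(\tfrac18+\varepsilon_n\right)|\Sigma_\gamma| .
$$
Since $|\Sigma_\gamma|=4\pi(\gamma-1)$, both assertions follow by taking $\eta$ small. ∎

## 4. Short maps

### 4.1. Proof of Proposition 1.5

Let $\Pi\colon\mathbb R^n\to\mathbb S^n$ be the inverse stereographic projection. Every Möbius transformation $T$ is an isometry of $\mathbb S^n$ composed with a map that reads $y\mapsto(y-P)/t$ in stereographic coordinates, where $P\in\mathbb R^n$ and $t>0$. Consequently, for an immersion $F\colon M\to\mathbb R^n$ with induced metric $g'$,
$$
\sup_T\operatorname{Vol}\big(M,(T\circ\Pi\circ F)^*g_{can}\big)=\sup_{P,t}\int_MK_t(|F-P|)\,dv_{g'} .\tag{4.1}
$$

Let $\varepsilon>0$. The tensor $(1+\varepsilon)g-f^*g_{eucl}$ is a smooth Riemannian metric. By Nash's theorem [Na], it is induced by a smooth map $e\colon M\to\mathbb R^{\nu_d}$. The map $F=(f,e)$ induces the metric $(1+\varepsilon)g$, so it is a conformal immersion into $\mathbb R^{m+\nu_d}$.

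For $P=(p,p')$ we have $|F-P|\geqslant|f-p|$, and $K_t$ is decreasing. By (4.1),
$$
V_{m+\nu_d}(M,[g])\leqslant(1+\varepsilon)^{d/2}\sup_{p,t}\int_MK_t(|f-p|)\,dv_g .
$$
Letting $\varepsilon\to0$ proves the proposition. No estimate on $e$ is needed. ∎

### 4.2. A map for large scales

In the rest of the paper $(M,h)$ is a closed hyperbolic $d$-manifold with the net $\{x_i\}$ and cells $\{M_i\}$ of Section 2.1.

**Lemma 4.1.** For every $R\geqslant2$ and every integer $q\geqslant1$ there is a smooth map $\phi\colon M\to\mathbb R^q$ with $|\phi|=1$ such that
$$
\phi^*g_{eucl}\leqslant\left(b_d+\frac C{R^2}\right)h\tag{4.2}
$$
and, for every unit vector $w\in\mathbb R^q$,
$$
\int_M\langle\phi,w\rangle^2dv_h\leqslant Ce^{2(d-1)R}\left(\frac{|M|}q+1\right).\tag{4.3}
$$

*Proof.* Distribute the cells one at a time among $q$ groups, always adding the next cell to a group of least volume. This gives a partition $M=E_1\sqcup\dots\sqcup E_q$ into unions of cells with
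$$
|E_j|\leqslant\frac{|M|}q+C .
$$

Let $\widetilde E_j\subset\mathbb H^d$ be the preimage of $E_j$, and let $k$ be the kernel of Lemma 2.3. The functions
$$
P_j(x)=\int_{\widetilde E_j}k(x,y)^2\,dy
$$
are smooth and $\Gamma$-invariant, and $\sum_jP_j=1$. The kernel $\sum_{\alpha\in\Gamma}k(x,\alpha y)^2$ on $M\times M$ is symmetric and has integral $1$ in each variable. Hence $\int_MP_j\,dv_h=|E_j|$.

For $\tau\geqslant0$ define $\phi^\tau\colon M\to\mathbb R^q$ by
$$
\phi^\tau_j=\left(\frac{P_j+\tau}{1+q\tau}\right)^{1/2}.
$$
Then $|\phi^\tau|=1$, and $\phi^\tau$ is smooth if $\tau>0$. In that case the Cauchy–Schwarz inequality gives, for a unit tangent vector $\xi$,
$$
|\partial_\xi\phi^\tau_j|^2\leqslant\frac{|\partial_\xi P_j|^2}{4(P_j+\tau)}\leqslant\int_{\widetilde E_j}|\partial_\xi k(x,y)|^2\,dy .
$$
Summing over $j$ and using Lemma 2.3 proves (4.2) for every $\tau>0$.

If $P_j(x)\neq0$, then $E_j$ contains a cell $M_i$ with $x_i\in B(x,R+\delta)$. By Lemma 2.1, at each point at most $S=Ce^{2(d-1)R}$ of the functions $P_j$ are nonzero. By Cauchy–Schwarz again, $\langle\phi^0,w\rangle^2\leqslant S\sum_jw_j^2P_j$. Therefore
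$$
\int_M\langle\phi^0,w\rangle^2dv_h\leqslant S\max_j|E_j| .
$$
Since $\phi^\tau\to\phi^0$ uniformly as $\tau\to0$, the map $\phi=\phi^\tau$ satisfies (4.3) for small $\tau>0$ and all unit vectors $w$. ∎

### 4.3. A map for small scales

We now combine the charts of Lemma 2.2 into a map to a space of bounded dimension. We colour the net as in Assouad's embedding theorem [As]. To keep the images of different cells from accumulating, we also give each cell a label in a cube.

**Lemma 4.2.** There are $m_1=m_1(d)$ and a smooth map $\psi\colon M\to\mathbb R^{m_1}$ such that $|d\psi|\leqslant C$ and
$$
\big|\{|\psi-p|\leqslant r\}\big|\leqslant C\left(r^d+|M|\,r^{d+1}\right)\qquad\text{for all }p\in\mathbb R^{m_1},\ r>0 .\tag{4.4}
$$

*Proof.* **Step 1: labels.** Number the cells so that $|M_1|\geqslant|M_2|\geqslant\dots$, and define $\sigma_i>0$ by $(2\sigma_i)^{d+1}=|M_i|/|M|$. Choose points $z_i\in[0,1]^{d+1}$ successively so that
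$$
|z_i-z_j|_\infty\geqslant\sigma_j\qquad\text{for all }j<i .
$$
This is possible because the excluded set has volume at most $\sum_{j<i}|M_j|/|M|<1$. Since $\sigma_j\geqslant\sigma_i$ for $j<i$, the open cubes with centres $z_i$ and sides $\sigma_i$ are pairwise disjoint.

Fix $z\in\mathbb R^{d+1}$ and $r>0$, and consider the indices $i$ with $|z_i-z|\leqslant r$. The cubes with centres $z_i$ and sides $\min\{\sigma_i,r\}$ are disjoint and lie in a cube of side $3r$. So at most $3^{d+1}$ of these indices have $\sigma_i>r$, and the others satisfy $\sum\sigma_i^{d+1}\leqslant(3r)^{d+1}$. It follows that
$$
\sum_{i\,:\,|z_i-z|\leqslant r}\min\{|M_i|,r^d\}\leqslant3^{d+1}r^d+6^{d+1}|M|\,r^{d+1}.\tag{4.5}
$$

**Step 2: the map.** By Lemma 2.1, the indices can be split into classes $I_1,\dots,I_J$, with $J=J(d)$, so that the balls $B(x_i,2\delta)$ within one class are disjoint.

Let $u_i$ be the map of Lemma 2.2 on $B(x_i,2\delta)$. Let $\zeta_i\colon M\to[0,1]$ be a smooth function with compact support in $B(x_i,2\delta)$, equal to $1$ on $B(x_i,\delta)$ and with $|d\zeta_i|\leqslant C$. Such a function is obtained by mollifying a Lipschitz function of the distance to $x_i$. Put
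$$
\psi=(\psi_1,\dots,\psi_J),\qquad\psi_a=\sum_{i\in I_a}\zeta_i\cdot(u_i,z_i)\ \in\ \mathbb R^{m_0}\times\mathbb R^{d+1}.
$$
The summands in $\psi_a$ have disjoint supports, and $u_i$, $du_i$, $z_i$ are bounded. Hence $|d\psi|\leqslant C$.

**Step 3: the volume bound.** Write $p=(p_a',p_a'')_{a=1}^J$ accordingly, and let $i\in I_a$. On the cell $M_i$ one has $\psi_a=(u_i,z_i)$. So the set $M_i\cap\{|\psi-p|\leqslant r\}$ is empty unless $|z_i-p_a''|\leqslant r$. By (2.1) its volume is at most $C\min\{|M_i|,r^d\}$. Summing over $i\in I_a$ with (4.5), and then over $a$, gives (4.4). ∎

## 5. Proof of Theorem 2.4

Recall that $N=\min\{n,|M|\}$. Set
$$
R=\frac{\log N}{4(d-1)},\qquad q=\left\lfloor\frac N2\right\rfloor,\qquad t_0=R^{-d-2}.
$$
We take $N_0$ so large that $R\geqslant2$ and $q+m_1+\nu_d\leqslant n$, and we enlarge it once more below.

With $\phi$ and $\psi$ from Lemmas 4.1 and 4.2, define
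$$
f=\left(\phi,\ R^{-1}\psi\right)\colon M\to\mathbb R^q\times\mathbb R^{m_1}.
$$
By (4.2) and the bound $|d\psi|\leqslant C$, the map $f$ is short for the metric $Lh$, where
$$
L=b_d+\frac C{R^2}.
$$
It remains to estimate
$$
I(p,t)=\int_MK_t(|f-p|)\,dv_h,\qquad p=(p',p'')\in\mathbb R^q\times\mathbb R^{m_1},\quad t>0 .
$$

### 5.1. The range $t\leqslant t_0$

Here we use only the second component of $f$. By (4.4),
$$
\big|\{|f-p|\leqslant r\}\big|\leqslant C\left(R^dr^d+|M|R^{d+1}r^{d+1}\right).
$$
The layer cake formula and the substitution $r=ts$ give
$$
I(p,t)=\int_0^\infty|K_t'(r)|\,\big|\{|f-p|\leqslant r\}\big|\,dr\leqslant C\int_0^\infty|K_1'(s)|\left(R^ds^d+|M|R^{d+1}t\,s^{d+1}\right)ds .
$$
The last integral converges because $|K_1'(s)|=O(s^{-2d-1})$ and $d\geqslant2$. Since $t\leqslant R^{-d-2}$,
$$
I(p,t)\leqslant C\left(R^d+\frac{|M|}R\right).
$$
We have $|M|\geqslant N=e^{4(d-1)R}$. Hence for large $N_0$
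$$
I(p,t)\leqslant|M| .\tag{5.1}
$$

### 5.2. The range $t\geqslant t_0$

Here we use only the first component. Write $p'=aw$ with $a\geqslant0$ and $|w|=1$, and let
$$
Z=\{x\in M:\ |\langle\phi(x),w\rangle|>R^{-1}\}.
$$

Outside $Z$ one has
$$
|\phi-p'|^2\geqslant1-\frac{2a}R+a^2\geqslant1-R^{-2}.
$$
Since $K_t(r)\leqslant r^{-d}$ for every $t$, it follows that
$$
K_t(|f-p|)\leqslant(1-R^{-2})^{-d/2}\leqslant1+\frac C{R^2}\qquad\text{on }M\setminus Z .
$$

On $Z$ we use the bound $K_t\leqslant(2/t_0)^d$. By our choices, $e^{2(d-1)R}=N^{1/2}$ and $|M|/q+1\leqslant C|M|/N$. Chebyshev's inequality and (4.3) give
$$
|Z|\leqslant CR^2N^{-1/2}|M| .
$$
Adding the two contributions, and using $N^{-1/2}=e^{-2(d-1)R}$, we obtain
$$
I(p,t)\leqslant\left(1+\frac C{R^2}+CR^{2+d(d+2)}N^{-1/2}\right)|M|\leqslant\left(1+\frac C{R^2}\right)|M| .\tag{5.2}
$$

### 5.3. Conclusion

Apply Proposition 1.5 to the map $f$ and the metric $g=Lh$. By (5.1) and (5.2),
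$$
V_n(M,[h])\leqslant L^{d/2}\sup_{p,t}I(p,t)\leqslant b_d^{\,d/2}\,|M|\left(1+\frac C{R^2}\right).
$$
Since $R$ is a fixed multiple of $\log N$, Theorem 2.4 follows. ∎
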